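\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bM}{\mathbf M}
\newcommand{\bT}{\mathbf T}
\newcommand{\bR}{\mathbf R}
\newcommand{\bD}{\mathbf D}
\newcommand{\bm}{\mathbf m}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\ee}{\mathfrak e}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Breakdown criterion below Lipschitz regularity]
{A breakdown criterion for the Einstein vacuum equations below Lipschitz regularity}
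\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\bf Introduction}

Let $(\bM,g)$ be the maximal globally hyperbolic development of smooth vacuum data on a closed connected $3$-manifold. Suppose that it has a Cauchy surface of constant mean curvature (CMC) $t_0<0$. The CMC conjecture predicts that this surface belongs to a CMC foliation along which the mean curvature takes every value permitted by the topology. The conjecture is open, and one would like to know what must happen if the foliation stops.

Let $M_*=\bigcup_{t_0\le t<t_*}\Sigma_t$, with $t_*<0$, be foliated by CMC Cauchy surfaces $\Sigma_t$ of mean curvature $t$. We write $\bT$ for the future unit normal, $n$ for the lapse and $k$ for the second fundamental form. The connection and curvature of $g$ are $\bD$ and $\bR$, and $\nabla$ is the connection of $\Sigma_t$. Tensors are measured with the Riemannian metric $\hat g=g+2\bT^\flat\otimes\bT^\flat$. The deformation tensor $\pi=\bD\bT$ satisfies $|\pi|^2=|k|^2+|\nabla\log n|^2$, and the lapse solves
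\begin{equation}\label{lapse}
-\Delta n+|k|^2n=1 .
\end{equation}

Anderson \cite{An01} showed that the foliation continues past $t_*$ if $\bR$ is bounded. Klainerman and Rodnianski \cite{KR} reduced the hypothesis to
\begin{equation}\label{KR}
\sup_{t<t_*}\|\pi\|_{L^\infty(\Sigma_t)}<\infty,
\end{equation}
and Wang \cite{W} reduced it further to
\begin{equation}\label{Wang}
\int_{t_0}^{t_*}\|\pi\|_{L^\infty(\Sigma_t)}\,dt<\infty .
\end{equation}
Asymptotically flat, localized and non-vacuum versions are in \cite{Pa1,Pa2,Sh,VM}. For maximal foliations, the bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel \cite{KRS} gives continuation as long as $\bR$ is bounded in $L^2$ and the slices do not collapse.

All these criteria control either the supremum of first derivatives of the metric or a norm of its second derivatives. The supremum enters through the energy estimate, whose growth factor is $\exp(C\int\|\pi\|_{L^\infty}dt)$. Our first result shows that neither kind of control is needed.

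\begin{theorem}[Main theorem I]\label{main1}
Let $q\ge4000$. Assume that
\begin{equation}\label{Lq}
\sup_{t<t_*}\big(\|k\|_{L^q(\Sigma_t)}+\|\nabla\log n\|_{L^q(\Sigma_t)}\big)<\infty,
\end{equation}
and that the Sobolev inequality $\|f\|_{L^6(\Sigma_t)}\le C_S\|f\|_{H^1(\Sigma_t)}$ holds with $C_S$ independent of $t$. Then the CMC foliation extends beyond $t_*$.
\end{theorem}

The Sobolev inequality excludes collapse, as the volume radius does in \cite{KRS}. It holds automatically under \eqref{KR}, so Theorem \ref{main1} contains the theorem of \cite{KR}. Conditions \eqref{Wang} and \eqref{Lq} do not imply one another.

The phenomenon depends neither on the gauge nor on the dimension, and it has a scale invariant form. Let $\Sigma$ be a closed connected manifold of dimension $N-1\ge3$. Fix a smooth product Riemannian metric $\bar g$ on $[0,T]\times\Sigma$, with connection $\p$. Let $W(p)$ be the $\bar g$-ball of radius $(T-t(p))/2$ about $p$.

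\begin{theorem}[Main theorem II]\label{main2}
Let $q\ge1000N$ and $\Lambda\ge1$. There is $\ep_0=\ep_0(N,\Lambda)>0$ with the following property. Let $g$ be a smooth vacuum metric on $M=[0,T)\times\Sigma$ with $|g|_{\bar g}+|g^{-1}|_{\bar g}\le\Lambda$ and $g^{-1}(dt,dt)\le-\Lambda^{-1}$. If
\begin{equation}\label{small}
\limsup_{t(p)\to T}\ (T-t(p))^{1-N/q}\,\|\p g\|_{L^q(W(p))}\le\ep_0,
\end{equation}
then $M$ has compact closure in the maximal development of $\{0\}\times\Sigma$. In particular this holds if $\p g\in L^q(M)$.
\end{theorem}

Thus at a first singular time the metric cannot stay nondegenerate and in $W^{1,q}$, whatever coordinates are used. To our knowledge these are the first continuation criteria for the Einstein equations without symmetry that involve only an $L^q$ norm of first derivatives with $q$ finite. We have not optimized the constant $1000$, and we do not settle the CMC conjecture.

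Both theorems follow from a local estimate. Let $\bm$ be the Minkowski metric on $\R^N=\{x=(t,x')\}$, and put
\begin{gather*}
Z_\eta=\{-10\le t\le\eta,\ |x'|\le30\},\\
Z^+=\{-\tfrac12\le t\le0,\ |x'|\le1\},\qquad Z^-=\{-4\le t\le-1,\ |x'|\le12\}.
\end{gather*}

\begin{theorem}\label{local}
Let $q=1000N$ and $s=N+4$. There is $C_0=C_0(N)$ such that for all $\eta,\kappa\in(0,\frac1{10})$ there is $\ep>0$ with the following property. Every smooth vacuum metric on $Z_\eta$ with $\|g-\bm\|_{W^{1,q}(Z_\eta)}\le\ep$ satisfies
\[
\|\bD^{s-2}\bR\|_{L^2(Z^+)}\le C_0\|\bD^{s-2}\bR\|_{L^2(Z^-)}+\kappa\big(1+\|\bD^{s-2}\bR\|_{L^2(Z_\eta)}\big).
\]
\end{theorem}

Let us describe the difficulty. The metric
\[
-dt^2+\big(dx+(1+\operatorname{sgn}(x)|x|^\alpha)\,dt\big)^2+|dy|^2
\]
is locally in $W^{1,q}$ for $\alpha<1$ close to $1$. Its null curves $\dot x=-\operatorname{sgn}(x)|x|^\alpha$ merge in finite time, so waves on it suffer an infinite blue shift. The vacuum equations must therefore be used for the coefficients of the wave operator, and at all frequencies at once. We do this in three steps.

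First, we pass to a gauge that is elliptic in space-time. In it each dyadic piece of the metric is nearly a transverse traceless wave. The force that such a wave exerts on a null geodesic may be large, but its average over a time slightly longer than the wavelength is small. Summing over frequencies bounds the blue shift.

Second, we do not control the differential of the geodesic flow, so we cannot transport a symbol along it. Instead we bound the blue shift for all approximate geodesics as well, and use the value function of a control problem as the symbol in a positive commutator estimate.

Third, three waves of comparable frequency can resonate only if they are parallel, and then the cubic terms cancel. We quantify this with a Landau--Kolmogorov inequality. No light cone or parametrix for the wave equation is constructed.

The closest result that we know is the theorem of Ai, Ifrim and Tataru \cite{AIT} on time-like minimal surfaces. They use normal forms to continue solutions as long as the induced metric lies in $L^2_tB^{1/2}_{\infty,2}$. The vacuum equations were used to gain regularity along null geodesics in \cite{KRrough}, and trilinear null structure is central in \cite{KRS}. Frequency dependent time intervals go back to \cite{BC,Ta}. Escape functions are H\"ormander's \cite{Ho}, and Lyapunov functions built from penalized pseudo-orbits appear in \cite{FP}. The blow-up argument of Section \ref{sec8} is modelled on \cite{An90,AC}.

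Section \ref{sec2} sets up the gauge and the symbol calculus. Section \ref{sec3} derives the frequency localized equations. The blue shift is estimated in Section \ref{sec4} and the cubic terms in Section \ref{sec5}. Theorems \ref{local}, \ref{main2} and \ref{main1} are proved in Sections \ref{sec6}, \ref{sec7} and \ref{sec8}.

\section{\bf Preliminaries}\label{sec2}

By H\"older's inequality it suffices to treat $q=1000N$. We fix
\[
q=1000N,\qquad \de=N/q=10^{-3},\qquad s=N+4 .
\]
Frequencies are written $\xi=(\xi_0,\xi')$, and $\|\cdot\|$ is the norm of $L^2(\R^N)$. We use the space-time Littlewood--Paley decomposition $f=\sum f_\mu$, $f_\mu=P_\mu f$, over $\mu=1,2,4,\dots$. For $\mu\ge2$, $P_\mu=\varphi(D/\mu)$ with $0\le\varphi\le1$ radial and supported in $\frac12\le|\xi|\le2$.

\subsection{\bf The linearized equations}
For a Lorentz metric $\gamma$ close to $\bm$ and a symmetric $2$-tensor $f$, set
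\begin{gather*}
\Box_\gamma f=\gamma^{\rho\sigma}\p_\rho\p_\sigma f,\qquad
(\Div_\gamma f)_\beta=\gamma^{\rho\sigma}\p_\rho f_{\sigma\beta},\qquad
(\dv f)_\beta=\textstyle\sum_\rho\p_\rho f_{\rho\beta},\\
2(\Lc_\gamma f)_{\alpha\beta}=\gamma^{\rho\sigma}(\p_\rho\p_\alpha f_{\sigma\beta}+\p_\rho\p_\beta f_{\sigma\alpha}-\p_\rho\p_\sigma f_{\alpha\beta}-\p_\alpha\p_\beta f_{\rho\sigma}).
\end{gather*}
Thus $\dv$ is the Euclidean divergence, and $\Lc_\gamma$ is the principal part of the linearized Ricci operator. If $f$ has frequency $|\xi|\approx\mu$, we put
\[
\A_\gamma f=(\mu^{-2}\Lc_\gamma f,\ \mu^{-1}\dv f),\qquad
\B_\gamma f=(\mu^{-2}\Box_\gamma f,\ \mu^{-1}\Div_\gamma f,\ \tr_\gamma f).
\]
Let $J_\gamma$ be the indefinite Hermitian form $|\det\gamma|^{1/2}\gamma^{\alpha\rho}\gamma^{\beta\sigma}f_{\alpha\beta}\bar f_{\rho\sigma}$.

\begin{lemma}\label{alg}
For $|\xi|\approx\mu$ the symbols satisfy:
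\begin{enumerate}
\item[(a)] $\B_\gamma(\xi)=\mathcal M(\gamma,\xi/\mu)\A_\gamma(\xi)$ for a smooth matrix $\mathcal M$;
\item[(b)] $J_\gamma+C\A_\gamma(\xi)^*\A_\gamma(\xi)\ge C^{-1}$ for a constant $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\mu=1$ and replace $\p$ by $\xi$. Let $L=\gamma^{-1}\xi$ and $p=\xi(L)$, and let $E$ be the vector with components $\xi_\alpha/|\xi|^2$. With $G=f(L,\cdot)-\frac12(\tr_\gamma f)\xi$ we have
\[
2\Lc_\gamma f=-pf+\xi\otimes G+G\otimes\xi .
\]
Write $\equiv$ for equality modulo linear functions of $\A_\gamma f$ with smooth coefficients. Then $f(E,\cdot)\equiv0$. Inserting $E$ above gives $G+G(E)\xi\equiv0$, so $G(E)\equiv0$ and $G\equiv0$. Hence $pf\equiv0$, $\tr_\gamma f=2f(L,E)-2G(E)\equiv0$ and $f(L,\cdot)\equiv0$. This is (a).

If $\A_\gamma f=0$ and $f\ne0$, then $p=0$ and $f$ annihilates $L$ and $E$. These vectors span a Lorentzian plane, since $L$ is null and $\gamma(L,E)=1$. So $J_\gamma(f)>0$, and (b) follows by compactness.
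\end{proof}

\subsection{\bf An elliptic gauge}

\begin{lemma}\label{gauge}
Let $Z$ be a compact cylinder and $Z'$ a compact subset of its interior. Let $g$ be smooth on $Z$, with $\ep=\|g-\bm\|_{W^{1,q}(Z)}$ small. Then there is a smooth embedding $\Psi$ of a neighborhood of $Z'$ into $Z$ such that $h=\Psi^*g-\bm$ satisfies
\[
\dv h=0,\qquad \|\Psi-\mathrm{id}\|_{W^{2,q}}+\|h\|_{W^{1,q}}\les\ep .
\]
The neighborhood and the constants depend only on $Z$ and $Z'$.
\end{lemma}

\begin{proof}
Cut off $g-\bm$ outside a neighborhood of $Z'$, and take a ball $B\supset Z$. With $\Psi^\alpha=x^\alpha+\bm^{\alpha\beta}\omega_\beta$, the gauge condition reads
\[
\Delta\omega+\p\dv\omega=-\dv F(\omega),\qquad F(\omega)=\bm^{\alpha\beta}\p\omega_\alpha\otimes\p\omega_\beta+\Psi^*(g-\bm),
\]
where $\Delta$ is the Euclidean Laplacian. The Lam\'e operator on the left is an isomorphism from $W^{2,q}\cap W_0^{1,q}(B)$ to $L^q(B)$. For small $\omega$ we have $\|F(\omega)\|_{W^{1,q}}\les\ep+\|\omega\|_{W^{2,q}}^2$. So the associated fixed point map preserves a ball of radius $C\ep$ in $W^{2,q}\cap W_0^{1,q}$. This ball is compact in $C^1$, and the map is continuous on it in the $C^1$ topology. Schauder's theorem gives a solution. The system is quasilinear and elliptic, so the solution is smooth.
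\end{proof}

We shall often use the Gagliardo--Nirenberg--Moser inequality
\begin{equation}\label{GN}
\Big\|\prod_i\p^{a_i}f_i\Big\|\les\sum_i\|f_i\|_{H^s}\prod_{j\ne i}\|f_j\|_{L^\infty},\qquad \sum_i|a_i|\le s,
\end{equation}
which also holds on a ball.

\begin{lemma}\label{ell}
Let $g=\bm+h$ be smooth, with $\|h\|_{L^\infty}$ smaller than a constant depending on $N$.
\begin{enumerate}
\item[(a)] If $h\in C_c^\infty$, then $\|\bD^{s-2}\bR\|\le C(N)\|h\|_{H^s}$.
\item[(b)] If $\dv h=0$ on a bounded open set $U_2$, and $U_1\Subset U_2$, then
\[
\|h\|_{H^s(U_1)}\le C(U_1,U_2)\big(\|\bD^{s-2}\bR\|_{L^2(U_2)}+\|h\|_{L^\infty(U_2)}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The components of $\bD^{s-2}\bR$ are derivatives of order $s-2$ of the linearized Riemann tensor of $h$, plus terms that are at least quadratic in $h$ and carry $s$ derivatives. So \eqref{GN} gives (a).

The symbol of the linearized Riemann tensor has kernel $\{\xi\otimes\omega+\omega\otimes\xi\}$, on which the symbol of $\dv$ is injective. The two operators therefore form an overdetermined elliptic system. On every ball $B_r\subset U_2$, elliptic regularity and \eqref{GN} give
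\[
\|\p^sh\|_{L^2(B_{r/2})}\les\|h\|_{L^\infty}\|\p^sh\|_{L^2(B_r)}+\|\bD^{s-2}\bR\|_{L^2(B_r)}+r^{\frac N2-s}\|h\|_{L^\infty}.
\]
The first term on the right is removed by the covering lemma of \cite[\S2.8]{Si}.
\end{proof}

\subsection{\bf Symbol calculus}
Let $\la$ be large. We write $a\in S(Q)$ if, for all $\alpha$ and $\beta$,
\[
|\p_x^\alpha\p_\xi^\beta a|\les Q\,\la^{(1-20\de)|\alpha|-(1-10\de)|\beta|}.
\]
Let $\Op(a)=a(x,D)$. After a symplectic dilation this is the standard semiclassical calculus with parameter $\la^{-10\de}$. We use the following facts \cite[\S\S18.4--18.6]{Ho}.
\begin{enumerate}
\item[(S1)] If $a\in S(Q)$, then $\|\Op(a)\|\les Q$. If $\p_x\p_\xi a\in S(Q)$, then $\|\Op(a)^*-\Op(a^*)\|\les Q$.
\item[(S2)] If $\p_\xi^ja\in S(Q_1)$ and $\p_x^jb\in S(Q_2)$, then $\Op(a)\Op(b)$ differs from $\sum_{|\alpha|<j}\Op(\p_\xi^\alpha a\,D_x^\alpha b)/\alpha!$ by an operator of norm $\les Q_1Q_2$.
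\item[(S3)] If $b\in S(Q)$ is a nonnegative Hermitian matrix, then
\[
\operatorname{Re}(\Op(b)f,f)\gtrsim-\la^{-10\de}Q\|f\|^2 .
\]
\end{enumerate}
Errors that are smaller than every power of $\la^{-1}$ are called negligible. Up to such errors, the operators $\Op(a)$ enlarge supports in $x$ by $o(1)$ and in $\xi$ by $o(\la)$. Differential operators will act only on frequency localized functions, and we cut off their symbols without comment.

\section{\bf Frequency localized equations}\label{sec3}

Fix $\eta\in(0,\frac1{10})$ and put
\[
U=\{-5<t<\eta,\ |x'|<20\},\qquad U'=\{-4\le t\le\tfrac34\eta,\ |x'|\le15\}.
\]
From here through Proposition \ref{prop} we assume that $g=\bm+h$, where
\begin{equation}\label{standing}
h\in C_c^\infty(\{|x|<100\}),\quad \|h\|_{W^{1,q}}\le\ep,\quad \Ric(g)=0\text{ and }\dv h=0\text{ on }U .
\end{equation}
Implicit constants may depend on $N$ and $\eta$, and $\ep$ and $\la^{-1}$ are small depending on these. Constants written $c_*$ or $C_*$ depend only on $N$. Put $X=1+\|h\|_{H^s}$. No constant depends on $X$. By Bernstein's inequality,
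\begin{equation}\label{bern}
\|\p^jh_\mu\|_{L^\infty}\les\ep\mu^{j-1+\de},\qquad\|h_\mu\|\les\mu^{-s}X .
\end{equation}

\begin{lemma}\label{pointwise}
Let $y\in U'$ and $\mu\ge2$, and let $\gamma$ be a constant metric near $\bm$. Then for all $x\in\R^N$,
\[
|\B_\gamma h_\mu(x)|\les\ep\mu^{-1+\de}\big((\mu^{-1}+|x-y|)^{1-\de}+|\gamma-g(y)|\big).
\]
\end{lemma}

\begin{proof}
By \eqref{bern} we may take $\gamma=g(y)$. The weight varies slowly at scale $\mu^{-1}$, so by Lemma \ref{alg}(a) it suffices to prove the bound for $\A_\gamma h_\mu$. If $x$ lies outside a fixed compact neighborhood of $U'$ in $U$, the bound follows from \eqref{bern}. On $U$ we have $\dv h=0$ and
\[
\Lc_\gamma h=\p\big((\gamma^{-1}-g^{-1})*\p h\big)+O(|\p h|^2).
\]
Apply $P_\mu$. The part of its kernel outside $U$ contributes $O(\ep\mu^{-\infty})$. Morrey's inequality gives $|g(z)-\gamma|\les|z-y|^{1-\de}$. By H\"older's inequality, the first term on the right then contributes $\les\ep\mu^{1+\de}(\mu^{-1}+|x-y|)^{1-\de}$. The second contributes $\les\ep\mu^{2\de}=\ep\mu^{1+\de}(\mu^{-1})^{1-\de}$.
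\end{proof}

Now fix a large dyadic $\la$, and set
\[
\mu_0=\la^{1-40\de},\qquad g_0=\bm+\sum_{\mu\le\mu_0}h_\mu,\qquad w=g-g_0 .
\]
Then $g_0$ is bounded in $C^{1-\de}$. For smooth functions $F$,
\begin{equation}\label{g0}
\begin{gathered}
F(g_0)\in S(1),\qquad\p F(g_0)\in S(\la^\de),\qquad\p^2F(g_0)\in S(\la^{1-39\de}),\\
\|w\|_{L^\infty}\les\la^{-1+41\de}.
\end{gathered}
\end{equation}
Let $\Ric'$ and $\Ric''$ be the derivatives of the Ricci operator at $g_0$. Taylor's formula reads
\begin{equation}\label{taylor}
\Ric(g)=\Ric(g_0)+\Ric'w+\mathcal R_2,\qquad \mathcal R_2=\tfrac12\Ric''(w,w)+\mathcal R_3 .
\end{equation}
Each term of $\mathcal R_j$ has two derivatives and at least $j$ factors of $w$. So \eqref{GN} gives
\begin{equation}\label{rem}
\|\mathcal R_j\|_{H^{s-2}}\les\|w\|_{L^\infty}^{j-1}X,\qquad j=2,3 .
\end{equation}

\begin{lemma}\label{L2}
For $\zeta\in C_c^\infty(U)$ and dyadic $\nu\ge\la/1000$,
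\[
\|\zeta\A_{g_0}h_\nu\|+\|\zeta\B_{g_0}h_\nu\|\les\la^{-1+41\de}\nu^{-s}X .
\]
\end{lemma}

\begin{proof}
Apply $\zeta P_\nu$ to \eqref{taylor}. By \eqref{standing} and \eqref{g0}, the terms $\zeta P_\nu\Ric(g)$, $P_\nu\Ric(g_0)$ and $\zeta\dv h_\nu$ are $O(\nu^{-\infty})$. The operator $\Ric'-\Lc_{g_0}$ has first order coefficients in $S(\la^\de)$ and zeroth order coefficients in $S(\la^{1-39\de})$. Commuting with $P_\nu$, we get
\[
\|P_\nu\Ric'w-\Lc_{g_0}h_\nu\|\les\la^\de\nu^{1-s}X .
\]
With \eqref{rem} this proves the bound for $\A$. For $\B$, apply $\mathcal M(g_0(x),D/\nu)$. By (S2) the composition error has norm $\les\nu^{-1}\la^\de$.
\end{proof}

\section{\bf The blue shift along null geodesics}\label{sec4}

\subsection{\bf The averaged force}

\begin{lemma}\label{avg}
Let $2\le\mu\le\mu_0$ and $\tau=\mu^{-1+4\de}$. Let $y\in U'$, and let $v=(1,v')$ be null for $g_0(y)$. Then
\[
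\Big|\int_0^\tau(\p h_\mu)(y+\sigma v)(v,v)\,d\sigma\Big|\les\ep\tau\mu^{-\de}.
\]
\end{lemma}

\begin{proof}
Put $\gamma=g_0(y)$, $A=\ep\mu^{-1+\de}$ and
\[
f(x)=\tau^{-1}\int_0^\tau h_\mu(x+\sigma v)\,d\sigma .
\]
Complete $v$ to a null frame $v,\underline v,e_i$ of $\gamma$, with $\gamma(v,\underline v)=-1$. A derivative in the direction $v$ integrates to boundary terms, so
\[
|f|\les A,\qquad|\p_vf|+\mu^{-1}|\p\p_vf|\les A/\tau=A\mu^{1-4\de}.
\]
Since $|\gamma-g(y)|\les\mu^{-1+\de}$, Lemma \ref{pointwise} gives $|\B_\gamma f|\les A\tau^{1-\de}\le A\mu^{-4\de}$ at distance $\les\tau$ from $y$.

Now $\Box_\gamma=-2\p_v\p_{\underline v}+\Delta_\perp$ with $\Delta_\perp=\sum\p_{e_i}^2$. Hence $|\Delta_\perp f|\les A\mu^{2-4\de}$ there. The interior gradient estimate for $\Delta_\perp$ on a ball of radius $\mu^{-1+2\de}$ gives $|\p_{e_i}f(y)|\les A\mu^{1-2\de}$. Finally
\[
(\Div_\gamma f)(v)=-\p_{\underline v}f(v,v)-\p_vf(\underline v,v)+\textstyle\sum_i\p_{e_i}f(e_i,v),
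\]
so $\p_{\underline v}f(v,v)$ obeys the same bound at $y$. Thus every derivative of $f(v,v)$ at $y$ is $\les A\mu^{1-2\de}=\ep\mu^{-\de}$.
\end{proof}

\subsection{\bf Approximate geodesics}
Write $\theta=\xi'/\la$ and $z=(x',\theta)$. Complete $\theta$ to a $g_0$-null covector with negative time component. Raising its index gives a future null vector $L=L^0v$, where $v=(1,v')$. Both $L^0$ and $v$ are smooth functions of $(g_0(x),\theta)$. Parametrized by $t$, the null geodesics of $g_0$ solve $\dot z=V(t,z)$, where
\[
V=\big(v',\ \tfrac12L^0(\p_{x'}g_0)(v,v)\big).
\]
We cut off $V$ so that it is unchanged for $\frac18\le|\theta|\le8$ and vanishes unless $\frac1{10}\le|\theta|\le10$. Then
\begin{equation}\label{V}
|V|+|\p_\theta V|\les\la^\de,\qquad|\p_xV|\les\la^{1-39\de}.
\end{equation}
The defect of a Lipschitz curve $z(t)$ on an interval $I$ is
\[
\ee(I)=\int_I|\dot z-V(t,z)|\,dt .
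\]

\begin{proposition}\label{blue}
Let $z(t)$, $t\in I$, be a Lipschitz curve with $x(t)=(t,x'(t))\in U'$, $\frac18\le|\theta(t)|\le8$ and $\ee(I)\le\la^{-6\de}$. Then the oscillation of $\theta$ on $I$ is $\les\ep+\la^{-6\de}$.
\end{proposition}

\begin{proof}
For $I'=[t_1,t_2]\subset I$ put
\[
\omega(I')=|I'|^{1/2}+\la^{6\de}\ee(I').
\]
Let $K$ be the least constant with $|\theta(t_2)-\theta(t_1)|\le K\omega(I')$ for all $I'$. It is finite because $V$ is bounded.

Fix $2\le\mu\le\mu_0$, and suppose first that $|I'|=\tau=\mu^{-1+4\de}$. On $I'$ the oscillation of $g_0(x(t))$ is $\les\tau^{1-\de}+\la^\de\ee(I')\les\omega(I')$. So $L^0$ and $v$ oscillate by $\les(1+K)\omega(I')$. The distance from $x(t)$ to $x(t_1)+(t-t_1)v(t_1)$ is therefore $\les\tau(1+K)\omega(I')+\ee(I')$. Comparing with this straight line, we obtain from Lemma \ref{avg} and \eqref{bern} that
\begin{align*}
\Big|\int_{I'}L^0\,\p h_\mu(v,v)\,dt\Big|
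&\les\ep\tau\mu^{-\de}+\ep(1+K)\tau\mu^{5\de}\omega(I')+\ep\mu^{5\de}\ee(I')\\
&\les\ep(1+K)\mu^{-\de}\big(|I'|+\la^{6\de}\ee(I')\big).
\end{align*}
The last expression is additive in $I'$. A general $I'$ is a union of intervals of length $\tau$ and one shorter interval. The shorter one contributes $\les\ep\mu^\de\tau^{1/2}|I'|^{1/2}$. Hence, for every $I'$,
\[
\Big|\int_{I'}L^0\,\p h_\mu(v,v)\,dt\Big|\les\ep(1+K)\mu^{-\de}\omega(I').
\]
This also holds for $\mu=1$, by \eqref{bern}. Summing over $\mu\le\mu_0$ in the equation for $\theta$ gives $K\le\la^{-6\de}+C\ep(1+K)$. Since $\omega(I)\les1$, the proposition follows.
\end{proof}

\subsection{\bf The escape function}
Put
\begin{gather*}
\Omega^+=\{-1\le t\le\tfrac\eta4,\ |x'|\le2,\ \tfrac14\le|\theta|\le2\},\\
\Omega^-=\{-3\le t\le-2,\ |x'|\le10\},\qquad U''=\{-3\le t\le\tfrac\eta2,\ |x'|\le10\}.
\end{gather*}

\begin{proposition}\label{escape}
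There is a real symbol $a_1(x,\xi')\in S(1)$, supported where $x\in U''$ and $\frac16\le|\theta|\le4$, such that $\p_xa_1,\ \la\p_\xi a_1\in S(\la^{7\de})$ and
\[
-(\p_t+V\cdot\p_z)a_1\ge\tfrac12\mathbf 1_{\Omega^+}-C_*\mathbf 1_{\Omega^-}-C\la^{-3\de}.
\]
\end{proposition}

\begin{proof}
Let $t_1=\frac34\eta$ and $\mathcal K=\{|x'|\le4,\ \frac15\le|\theta|\le3\}$. For $-4\le t\le t_1$ define
\[
F(t,z)=\la^{6\de}\inf\big\{\ee([t,t_1])+\operatorname{dist}(z(t_1),\mathcal K)\big\},
\]
the infimum being over Lipschitz curves with $z(t)=z$. A curve can move between two points in an arbitrarily short time, with defect arbitrarily close to their distance. Hence $F$ is $\la^{6\de}$-Lipschitz in $z$. By \eqref{V} it is $C\la^{7\de}$-Lipschitz in $t$. Following an exact trajectory costs nothing, so $F$ is nondecreasing along trajectories. Thus $a_0=\max(1-F,0)$ satisfies
\[
(\p_t+V\cdot\p_z)a_0\le0\quad\text{almost everywhere.}
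\]

We have $|v'|\le1.1$. By Proposition \ref{blue} and a continuity argument, trajectories issuing from $\Omega^+$ end in $\mathcal K$. So $a_0=1$ on $\Omega^+$. The same argument, run backward along a curve of cost less than $1$, shows that $a_0$ is supported where $|x'|\le9$ and $0.18\le|\theta|\le3.5$.

Let $\tilde a_0$ be the mollification of $a_0$ at scale $\la^{-1+20\de}$ in $x$ and $\la^{-10\de}$ in $\theta$. It has the required symbol bounds, and $|\tilde a_0-a_0|\les\la^{-4\de}$. Commuting the mollifier with $V\cdot\p_z$ costs $\|\p_za_0\|_{L^\infty}$ times the oscillation of $V$ at these scales. By \eqref{V},
\[
(\p_t+V\cdot\p_z)\tilde a_0\le C\la^{6\de}(\la^{-19\de}+\la^{-9\de})\le C\la^{-3\de}.
\]
Take $a_1=\chi(t)\tilde a_0$, where $\chi\ge0$ is smooth and supported in $[-3,\frac\eta2]$. We choose $\chi=2-t$ on $[-2,\frac\eta4]$, $\chi'\le0$ for $t\ge-2$, and $\chi$ independent of $\eta$ for $t\le-2$.
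\end{proof}

Choose smooth cutoffs $0\le\psi_1\le\psi\le1$, homogeneous of degree zero in $\xi$ and supported in $\{-2|\xi'|\le\xi_0\le-\frac12|\xi'|\}$. We require $\psi=1$ on the support of $\psi_1$, and $\psi_1=1$ on a conic neighborhood of $\{\xi_0=-|\xi'|\}$. Set
\[
a=\psi a_1,\qquad u=\sum_{\la/32\le\nu\le32\la}h_\nu,\qquad\tilde u=\Op(a)u,\qquad Y=\la^{-s}X .
\]
Then $\tilde u$ is supported in $U''$. Up to a negligible error, it has frequency in $\la/8\le|\xi|\le11\la$. By (S2), $\Op(a)$ commutes with $\B_{g_0}$ up to $O(\la^{-1+8\de})$. So Lemma \ref{L2} gives, for $\zeta\in C_c^\infty(U)$,
\begin{equation}\label{uu}
\|u\|+\|\tilde u\|\les Y,\qquad
\|\zeta\A_{g_0}u\|+\|\zeta\B_{g_0}u\|+\|\B_{g_0}\tilde u\|\les\la^{-1+41\de}Y .
\end{equation}

\section{\bf The trilinear estimate}\label{sec5}

\begin{lemma}\label{tri}
Let $\gamma$ be a constant metric near $\bm$, and let $0<\sigma\le1$. Let $f_1,f_2,f_3$ be Schwartz symmetric $2$-tensors of frequencies $\approx\mu_1,\mu_2,\mu_3$, where $\mu_1,\mu_3\les\mu_2$. Put $[f]_r=\|f\|_{L^r}+\sigma^{-1}\|\B_\gamma f\|_{L^r}$. Let $\mathcal T$ be the integral of a complete $\gamma$-contraction of $\p^{j_1}f_1\otimes\p^{j_2}f_2\otimes\p^{j_3}f_3$, where $j_1+j_2+j_3=2$. Then
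\[
|\mathcal T|\les\sigma^{1/2}\frac{\mu_2^3}{\min(\mu_1,\mu_3)}\,[f_1]_\infty[f_2]_2[f_3]_2 .
\]
\end{lemma}

\begin{proof}
Normalize the three norms to be $1$. The operator $\Box_\gamma$ is elliptic where $|\xi_0|\le|\xi|/2$, so the part of $f_i$ in this region has norm $\les\sigma$. We may therefore assume that $|\xi_0|\approx|\xi|$ on the Fourier supports. Denote the frequency of $f_i$ by $\xi^i$, so that $\xi^1+\xi^2+\xi^3=0$, and put $p_i=\gamma^{-1}(\xi^i,\xi^i)$.

Let $\phi_i$ be scalar components of $f_i$, and let $\omega(\xi)=\xi'/\xi_0$. For $y\in\R^{N-1}$ set
\[
F(y)=\int\phi_1\cdot e^{iy\cdot\omega(D)}\phi_2\cdot e^{-iy\cdot\omega(D)}\phi_3\,dx .
\]
The exponentials are unitary on $L^2$, so $|F|\les1$. The elliptic operator $\sum_{j,l\ge1}\gamma^{jl}\p_{y_j}\p_{y_l}$ inserts into the integral the symbol
\[
-\gamma^{-1}\Big(\frac{\xi^2}{\xi^2_0}-\frac{\xi^3}{\xi^3_0},\ \frac{\xi^2}{\xi^2_0}-\frac{\xi^3}{\xi^3_0}\Big)
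=-\frac{p_2}{(\xi_0^2)^2}-\frac{p_3}{(\xi_0^3)^2}+\frac{p_1-p_2-p_3}{\xi_0^2\,\xi_0^3}.
\]
Every term on the right applies $\Box_\gamma$ to one factor. Hence the result is $\les\sigma\mu_2/\mu_3$, uniformly in $y$. The interior gradient estimate on a ball of radius $(\sigma\mu_2/\mu_3)^{-1/2}$ gives $|\p_yF(0)|\les(\sigma\mu_2/\mu_3)^{1/2}$. We apply this with $\p_t\phi_2$ and $\p_t\phi_3$ in place of $\phi_2$ and $\phi_3$, and obtain
\begin{equation}\label{null}
\Big|\int\phi_1\,(\p_\alpha\phi_2\,\p_t\phi_3-\p_t\phi_2\,\p_\alpha\phi_3)\,dx\Big|\les\sigma^{1/2}\mu_2^2 .
\end{equation}

We turn to $\mathcal T$. If the two derivatives are contracted with each other, their symbol is a linear combination of $p_1,p_2,p_3$. In that case $|\mathcal T|\les\sigma\mu_2^2$. Otherwise some derivative $\xi^i_\alpha$ is contracted with an index of some $f_j$. Write
\[
\xi^i_\alpha=\frac{\xi^i_0}{\xi^j_0}\,\xi^j_\alpha+\frac{\xi^i_\alpha\xi^j_0-\xi^i_0\xi^j_\alpha}{\xi^j_0}.
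\]
The first term produces $\Div_\gamma f_j$ and contributes $\les\sigma\mu_2^2$. Since the frequencies sum to zero, the numerator of the second term is $0$ or $\pm(\xi^2_\alpha\xi^3_0-\xi^2_0\xi^3_\alpha)$. So \eqref{null} applies to it. The remaining derivative costs $\mu_2$, and the multiplier $1/\xi_0^j$ costs $\mu_j^{-1}$.
\end{proof}

Let $\langle f,f'\rangle=\int J_{g_0}(f,f')\,dx$ be the natural indefinite Hermitian pairing of $g_0$.

\begin{proposition}\label{source}
We have $|\langle\Ric'u,\tilde u\rangle|\les\la^{1-\de}Y^2$.
\end{proposition}

\begin{proof}
Pair \eqref{taylor} with $\tilde u$. The left side gives zero. The terms $\Ric(g_0)$ and $\Ric'(w-u)$ are negligible by frequency localization. By \eqref{rem}, $\mathcal R_3$ contributes $\les\la^{82\de}Y^2$.

The terms of $\Ric''(w,w)$ that contain derivatives of $g_0$ have the form $b\,w\,\p w$ or $c\,w\,w$, with $b\in S(\la^\de)$ and $c\in S(\la^{1-39\de})$. By \eqref{GN} they contribute $\les\la^{1+\de}\|w\|_{L^\infty}Y^2\les\la^{42\de}Y^2$.

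What remains is a sum of integrals, against $|\det g_0|^{1/2}dx$, of complete $g_0$-contractions of $w$, $w$ and $\bar{\tilde u}$ with two derivatives. Expand the two factors $w$ into pieces $h_\mu$ and $h_\nu$ with $\mu_0<\mu\le\nu$. Terms with $\nu<\la/1000$ are negligible, so let $\nu\ge\la/1000$.

Take a real Schwartz function $\rho$ with compactly supported Fourier transform and $\int\rho^3=1$. Put
\[
\ell=\la^{-1/2},\qquad\sigma=\la^{-1/2+40\de},\qquad\rho_y(x)=\rho((x-y)/\ell),
\]
and insert $1=\ell^{-N}\int\rho_y^3\,dy$. Points $y\notin U'$ contribute negligibly, because $\tilde u$ is supported in $U''$. For $y\in U'$ let
\[
\gamma=g_0(y),\qquad f_1=\rho_yh_\mu,\qquad f_2=\rho_yh_\nu,\qquad f_3=\rho_y\bar{\tilde u},
\]
where the negligible frequency tail of $\tilde u$ has been discarded. These have frequencies $\approx\mu,\nu,\la$.

Replacing $g_0$ by $\gamma$ has relative cost $\ell^{1-\de}\le\sigma$. Moving a derivative past $\rho_y$ has relative cost $\les(\ell\mu_0)^{-1}=\sigma$. Therefore Lemma \ref{pointwise}, Lemma \ref{L2} and \eqref{uu} give
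\[
[f_1]_\infty\les\mu^{-1+\de},\qquad
\ell^{-N}\!\int_{U'}[f_2]_2^2\,dy\les(\nu^{-s}X)^2,\qquad
\ell^{-N}\!\int_{U'}[f_3]_2^2\,dy\les Y^2 .
\]
The same two replacements turn our integral into $\ell^{-N}\int_{U'}|\det\gamma|^{1/2}\,\mathcal T\,dy$, with an error $\les\sigma\nu^{2-s}\mu^{-1+\de}XY$. By Lemma \ref{tri} and the Cauchy--Schwarz inequality in $y$, the total is
\[
\les\sum_{\mu>\mu_0}\ \sum_{\nu\ge\la/1000}\sigma^{1/2}\mu_0^{-1}\mu^{-1+\de}\nu^{3-s}XY\les\la^{3/4+101\de}Y^2 .\qedhere
\]
\end{proof}

\section{\bf Proof of Theorem \ref{local}}\label{sec6}

Fix smooth cutoffs $0\le\zeta_\pm\le1$ as follows. The function $\zeta_+$ is supported in $\{-1\le t\le\frac\eta4,\ |x'|\le2\}$ and equals $1$ on $\{-\frac34\le t\le\frac\eta8,\ |x'|\le\frac32\}$. The function $\zeta_-$ is independent of $\eta$, is supported in $\{-\frac72\le t\le-\frac32,\ |x'|\le11\}$, and equals $1$ on $\Omega^-$.

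\begin{proposition}\label{prop}
Let $\kappa>0$. If \eqref{standing} holds with $\ep$ small depending on $N,\eta,\kappa$, then
\[
\|\zeta_+h\|_{H^s}\le C_*\|\zeta_-h\|_{H^s}+\kappa X .
\]
\end{proposition}

\begin{proof}
We write $\simeq$ for equality up to $O(\la^{1-\de}Y^2)$.

\emph{Step 1: the wave operator.} Let $\mathring D$ be the connection of $g_0$, and let $P=\mathring D^\alpha\mathring D_\alpha$ act on $2$-tensors. This operator is symmetric for $\langle\cdot,\cdot\rangle$. With $G_\beta=\mathring D^\alpha u_{\alpha\beta}-\frac12\p_\beta\tr_{g_0}u$,
\[
2(\Ric'u)_{\alpha\beta}=-Pu_{\alpha\beta}+\mathring D_\alpha G_\beta+\mathring D_\beta G_\alpha+(\operatorname{Riem}(g_0)*u)_{\alpha\beta}.
\]
Pair this with $\tilde u$ and integrate the $G$ terms by parts. By \eqref{uu}, both $G$ and $\mathring D^\alpha\tilde u_{\alpha\beta}$ have $L^2$ norm $\les\la^{41\de}Y$ on $U''$. The curvature of $g_0$ is $O(\la^{1-39\de})$. Thus Proposition \ref{source} gives
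\[
\langle Pu,\Op(a)u\rangle\simeq0 .
\]

\emph{Step 2: the commutator.} By (S1) and (S2), $\Op(a)$ differs from its adjoint for $\langle\cdot,\cdot\rangle$ by an operator of norm $\les\la^{-1+17\de}$. Up to negligible errors this operator is localized near $U''$, where $Pu$ has norm $\les\la^{1+41\de}Y$. Taking imaginary parts in Step 1, we get $\langle[P,\Op(a)]u,u\rangle\simeq0$.

Let $p=g_0^{\alpha\beta}\xi_\alpha\xi_\beta$ and $H_p=\p_\xi p\cdot\p_x-\p_xp\cdot\p_\xi$. By (S2) and \eqref{g0},
\[
[P,\Op(a)]=i\Op(H_pa)+O(\la^{1-13\de}).
\]
Indeed, the second order remainders $\p_\xi^2p\,\p_x^2a$ and $\p_\xi^2a\,\p_x^2p$ have sizes $\la^{1-13\de}$ and $\la^{1-22\de}$. The lower order terms of $P$ contribute $O(\la^{1-32\de})$.

On the sheet $\{p=0,\ \xi_0<0\}$ we have $H_pa_1=2\la L^0(\p_t+V\cdot\p_z)a_1$, and $H_p\psi$ vanishes near $\{p=0\}$. Dividing by $p$, we obtain
\[
-H_pa=b+pr,\qquad b=-2\la L^0\psi\,(\p_t+V\cdot\p_z)a_1\in S(\la^{1+8\de}).
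\]
Here $r\in S(\la^{-1+8\de})$ is supported in the support of $a$. By (S2) and \eqref{uu}, $\langle\Op(pr)u,u\rangle\simeq0$. Hence $\langle\Op(b)u,u\rangle\simeq0$.

\emph{Step 3: positivity.} By Lemma \ref{alg}(b), the matrix $J=J_{g_0}+C_*\A_{g_0}^*\A_{g_0}$ lies between two positive constants on the support of $b$. By (S2) and \eqref{uu}, the added term does not affect the last identity. So, in the ordinary $L^2$ product,
\[
(\Op(bJ)u,u)\simeq0 .
\]
Let $a_+=\zeta_+(x)\varphi(\xi/\la)\psi_1(\xi)$. On its support, $\psi=1$ and $(t,z)\in\Omega^+$. Proposition \ref{escape} shows that, as matrices,
\[
bJ-c_*\la a_+^2+C_*\la\zeta_-^2+C\la^{1-3\de}\ge0 .
\]
We apply (S3), which loses $\la^{1-2\de}Y^2$, and divide by $\la$. This gives
\[
\|\zeta_+\psi_1(D)h_\la\|^2\le C_*\|\zeta_-u\|^2+C\la^{-\de}Y^2 .
\]
Since $h$ is real, the same bound holds with $\psi_1(-D)$. On the remaining frequencies $p$ is elliptic, and \eqref{uu} bounds that part of $\zeta_+h_\la$ by $C\la^{-\de}Y$. Therefore
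\begin{equation}\label{dyadic}
\la^{2s}\|\zeta_+h_\la\|^2\le C_*\la^{2s}\|\zeta_-u\|^2+C\la^{-\de}X^2 .
\end{equation}

\emph{Step 4: summation.} We have $\|[P_\la,\zeta_\pm]h\|\les\la^{-1-s}X$. Sum \eqref{dyadic} over $\la\ge\la_0$, and use $\|h\|\les\ep$ for the lower frequencies. This gives
\[
\|\zeta_+h\|_{H^s}^2\le C_*\|\zeta_-h\|_{H^s}^2+C\la_0^{-\de}X^2+C\la_0^{2s}\ep^2 .
\]
Choose $\la_0$ large and then $\ep$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Apply Lemma \ref{gauge} in $Z_\eta$, and cut off the resulting $h$ inside the region where the gauge holds. We obtain \eqref{standing} with $\eta/2$ in place of $\eta$ and $C\ep$ in place of $\ep$. For small $\ep$, the map $\Psi$ is as close to the identity in $C^1$ as we wish. In particular it changes the $L^2$ norms of $\bD^{s-2}\bR$ by at most a factor $2$. Lemma \ref{ell} now gives
\begin{gather*}
\|\bD^{s-2}\bR\|_{L^2(Z^+)}\le C_*\|\zeta_+h\|_{H^s},\qquad
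\|\zeta_-h\|_{H^s}\le C_*\|\bD^{s-2}\bR\|_{L^2(Z^-)}+C\ep,\\
X\le C\big(1+\|\bD^{s-2}\bR\|_{L^2(Z_\eta)}\big).
\end{gather*}
The theorem follows from Proposition \ref{prop}, applied with a smaller $\kappa$.
\end{proof}

\section{\bf Proof of main theorem II}\label{sec7}

In this section $M=[0,T)\times\Sigma$ is a smooth vacuum space-time with closed spacelike slices, and its lapse satisfies $\Lambda^{-1}\le n\le\Lambda$. We regard $M$ as a subset of the maximal development $\bM$ of its initial slice \cite{CBG}. The slices are Cauchy surfaces of $\bM$. So a causal curve in $\bM$ that joins two points of $M$ stays in $M$. Chart coordinates are now denoted by $(x^0,x')$. Put
\[
\mathcal C_\eta=\{-\eta^{-1}\le x^0\le1-\eta,\ |x'|\le\eta^{-1}\}.
\]
We call $M$ \emph{$\eta$-flat} if there is $t_1<T$ with the following property. Whenever $t_1\le t(p)<T'\le T$, there are $r>0$ and a smooth embedding $\Phi:\mathcal C_\eta\to M$ with $\Phi(0)=p$ and
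\begin{equation}\label{flat}
\begin{gathered}
\|r^{-2}\Phi^*g-\bm\|_{W^{1,q}(\mathcal C_\eta)}+\|r\Phi^*\bT-\p_0\|_{L^\infty(\mathcal C_\eta)}\le\eta,\\
\frac1{2\Lambda}\le\frac{T'-t\circ\Phi}{r(1-x^0)}\le2\Lambda .
\end{gathered}
\end{equation}

\begin{proposition}\label{cont}
There is $\eta_0=\eta_0(N,\Lambda)>0$ such that, if $M$ is $\eta$-flat for some $\eta\le\eta_0$, then $M$ has compact closure in $\bM$.
\end{proposition}

\begin{proof}
Constants $C$ here depend only on $N$ and $\Lambda$. We may assume $t_1\ge T/2$.

\emph{Step 1: scale invariant curvature bounds.} For $T'\le T$ and $t_1\le t(p)<T'$, put $d=T'-t(p)$ and
\[
\Nc(p)=d^{s-N/2}\|\bD^{s-2}\bR\|_{L^2(B(p,\,d/20\Lambda))},
\]
where the ball and the norm refer to $\hat g$. On this ball $t$ varies by at most $d/20$ from $t(p)$. In the chart \eqref{flat}, the ball lies in $\{|x|\le\frac14\}$.

Let $K$ be large, and rescale the chart by $x=(\frac14,0)+K\tilde x$. If $\eta$ is small depending on $K$, then Theorem \ref{local} applies to $(Kr)^{-2}g$ on the cylinder $\tilde x\in Z_{1/4K}$. The ball about $p$ lies in $Z^+$. Let $\mathcal S$ be the supremum of $\Nc$ over the image of $Z_{1/4K}$.

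At points of $Z^-$ we have $T'-t\approx Kr$, by \eqref{flat}. So $Z^-$ is covered by $C$ of the balls that define $\Nc$, with $C$ independent of $K$. The whole cylinder is covered by $C_K$ such balls. Hence
\[
\Nc(p)\le CK^{-(s-N/2)}\big(C_0\mathcal S+\kappa(1+C_K\mathcal S)\big).
\]
Given $\kappa'>0$, we choose $K$, then $\kappa$, and then $\eta_0$, so that
\begin{equation}\label{iter}
\Nc(p)\le\tfrac12\mathcal S+\kappa' .
\end{equation}
The points entering $\mathcal S$ satisfy $t\ge t(p)-C_K(T-t(p))$. So they satisfy $t\ge t_1$ whenever $t(p)\ge t_2$, for some $t_2<T$ independent of $T'$.

If $T'<T$, then $\Nc$ is bounded on $\{t_1\le t<T'\}$, because $g$ is smooth. On $\{t_1\le t\le t_2\}$ it is bounded uniformly as $T'\to T$. So \eqref{iter} bounds $\sup\Nc$ uniformly as $T'\to T$. Consequently $\Nc$ is bounded for $T'=T$ as well. Using \eqref{iter} once more, we find for $T'=T$ that
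\begin{equation}\label{Nsmall}
\limsup_{t(p)\to T}\Nc(p)\le2\kappa' .
\end{equation}

\emph{Step 2: extension.} Let $A=100\Lambda^2$. Take $t(p)$ close to $T$, use the chart \eqref{flat} with $T'=T$, and measure lengths in units of $r$. Apply Lemma \ref{gauge} on $\{|x^0|\le\frac12,\ |x'|\le4A\}$, and translate so that $p$ is again the origin. By \eqref{Nsmall} and Lemma \ref{ell},
\[
\|g-\bm\|_{H^s(|x^0|<1/4,\ |x'|<3A)}\le C(\kappa'+\eta).
\]
So the data induced on the disc $S=\{x^0=0,\ |x'|\le2A\}$ are close to trivial data in $H^{s-1}\times H^{s-2}$. Fix $\kappa'$ small and decrease $\eta_0$ accordingly. By classical local existence and continuous dependence in wave coordinates \cite{HKM}, these data have a smooth development on
\[
\{0\le x^0\le A/2,\ |x'|\le2A-2x^0\},
\]
whose metric is uniformly close to $\bm$.

In the chart, the slice through $p$ is a graph over $S$ and beyond with slope $O(\eta)$. Cutting off the graphing function gives a closed spacelike hypersurface that contains $S$ and separates $\bM$. It is therefore a Cauchy surface \cite{BILY}. Hence the development of the interior of $S$ embeds in $\bM$.

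Suppose that a future causal curve in $M$ starting at $p$ leaves the compact set $\{0\le x^0\le A/4,\ |x'|\le2x^0\}$ of this development. It must then reach $x^0=A/4$. The vertical segment from $S$ to that point is timelike, has length at least $A/8$, and lies in $M$. But by \eqref{flat} and $n\le\Lambda$, timelike curves in $M$ that start on $S$ have length at most $3\Lambda^2<A/8$. This is a contradiction. Thus $J^+(p)\cap M$ has compact closure in $\bM$.

Finally, as $p$ ranges over a late slice, finitely many of the sets $I^+(p)$ cover a later slice. They then cover the whole future of that slice in $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The lapse lies between $\Lambda^{-1}$ and $\Lambda$. We show that $M$ is $\eta_0$-flat if $\ep_0$ is small. Given $p$ and $T'$, put $d=T'-t(p)$ and $r=n(p)d$. Use the coordinate $t$ together with $\bar g$-normal coordinates on $\Sigma$ centered at $p$. In these coordinates let
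\[
\Phi(x)=p+r\big(x^0\bT(p)+x^ie_i\big),
\]
where $(e_i)$ is an orthonormal basis tangent to the slice at $p$. Then $T'-t\circ\Phi=d(1-x^0)$, and $r^{-2}\Phi^*g=\bm$ at the origin.

The set $\Phi(\mathcal C_{\eta_0})$ has diameter $\les d$, and $T-t\ge\eta_0d$ on it. It is therefore covered by a number of the balls $W(p')$ that is bounded in terms of $N$ and $\Lambda$. By \eqref{small}, for $t(p)$ close to $T$,
\[
\|\p(r^{-2}\Phi^*g)\|_{L^q(\mathcal C_{\eta_0})}\le C(N,\Lambda)\ep_0 .
\]
Morrey's inequality now gives \eqref{flat}, and Proposition \ref{cont} applies.
\end{proof}

\section{\bf Proof of main theorem I}\label{sec8}

Here $N=4$. We shall show that $M_*$ is $\eta$-flat for every $\eta>0$.

\subsection{\bf The lapse}
The maximum principle in \eqref{lapse} gives $n\le3/t_*^2$, and the volume of $\Sigma_t$ is bounded; see \cite[\S2]{W}. The uniform Sobolev inequality has two standard consequences \cite{He}. First, geodesic balls in $\Sigma_t$ of radius $\varrho\le1$ have volume $\gtrsim\varrho^3$. Second, by Moser iteration, $\|f\|_{L^\infty}\les\|\nabla f\|_{L^q}+\|f\|_{L^q}$.

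Dividing \eqref{lapse} by $n$ and integrating gives $\int n^{-1}\le\int|k|^2\les1$. Hence $f=\max(-\log n,0)$ is bounded in $L^q$, and $\nabla f$ is bounded in $L^q$ by \eqref{Lq}. So $f$ is bounded. We conclude that, for some $\Lambda$,
\begin{equation}\label{piq}
\Lambda^{-1}\le n\le\Lambda,\qquad \pi\in L^q(M_*,\hat g).
\end{equation}

\subsection{\bf Blow-up limits}
Let $r_h(p)$ be the $W^{1,q}$ harmonic radius of $\hat g$ at $p$. This is the supremum of the radii $\varrho$ for which $B(p,\varrho)$ has harmonic coordinates with $\frac12\le(\hat g_{\alpha\beta})\le2$ and $\varrho^{1-4/q}\|\p\hat g\|_{L^q}\le1$. We use two facts from \cite{An90,AC}. A local lower bound on $r_h$ gives pointed subconvergence, weakly in $W^{1,q}$ and strongly in $C^0$. Under strong $W^{1,q}$ convergence, $r_h$ is lower semicontinuous. Fix $t_1\in(t_0,t_*)$.

\begin{lemma}\label{blow}
Let $t(p_j)<T_j\le t_*$ with $t(p_j)\to t_*$. Let $r_j\to0$ with $(T_j-t(p_j))/r_j\to b\in[1,\infty]$. Suppose that, for some $c>0$,
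\[
r_h(p)\ge c\,r_j\,\frac{T_j-t(p)}{T_j-t(p_j)}\qquad\text{when }t_1\le t(p)<T_j .
\]
Then a subsequence of $(\{t<T_j\},r_j^{-2}g,r_j\bT,p_j)$ converges strongly in $W^{1,q}_{\rm loc}$ to $(\{x^0<b'\},\bm,\p_0,0)$, for some $b'\in(0,\infty]$. The functions $(t-t(p_j))/r_j$ converge locally uniformly to a function of $x^0$. Its derivative lies in $[\Lambda^{-1},\Lambda]$, and it tends to $b$ as $x^0\to b'$.
\end{lemma}

\begin{proof}
We work with the rescaled objects. By \eqref{piq}, the $L^q$ norm of $\pi$ is $\les r_j^{1-4/q}$, which tends to $0$. The hypothesis gives a weak limit of $\hat g$, exhausted by limits of bounded connected regions that stay away from $\{t=T_j\}$.

The Ricci identity expresses $\bR(\cdot,\cdot)\bT$ through $\bD\pi$. In a vacuum space-time of dimension four, these components determine $\bR$ algebraically. The connections of $g$ and $\hat g$ differ by a term linear in $\pi$. Hence, in harmonic coordinates,
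\[
\operatorname{Riem}(\hat g)=\p(F*\pi)+F*\p\hat g*\pi+F*\pi*\pi,
\]
where $F$ stands for smooth functions of $\hat g$ and $\bT$. Locally $L^{q/2}$ embeds compactly in $W^{-1,q}$. So $\operatorname{Riem}(\hat g)\to0$ in $W^{-1,q}$, and the right side of
\[
\p_\alpha(\hat g^{\alpha\beta}\p_\beta\hat g)=-2\Ric(\hat g)+F*\p\hat g*\p\hat g
\]
is precompact in $W^{-1,q}$. The coefficients converge uniformly. By the interior $W^{1,q}$ estimate, $\hat g$ converges strongly. Since $\pi\to0$, so do $\bT$ and $g$. The limit is flat and $\bT$ is parallel in it.

The $\hat g$-gradient of $t$ is $n^{-1}\bT$. So the rescaled time functions subconverge to a Lipschitz function that is constant along $\bT^\perp$ and increases along $\bT$ at a rate in $[\Lambda^{-1},\Lambda]$. Its level sets are complete and totally geodesic. The flow of $\bT$ identifies the limit with $(-\infty,b')\times\Sigma_\infty$, where $\Sigma_\infty$ is a complete flat $3$-manifold. The slices through $p_j$ converge to $\Sigma_\infty$ in $C^1$, because their normals converge uniformly. So balls in $\Sigma_\infty$ of every radius $\varrho$ have volume $\gtrsim\varrho^3$. This forces $\Sigma_\infty=\R^3$.
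\end{proof}

\subsection{\bf Conclusion}
We claim that, for some $c>0$,
\begin{equation}\label{rh}
r_h(p)\ge c\,(t_*-t(p))\qquad\text{for }t(p)\ge t_1 .
\end{equation}
Otherwise there are $T_j<t_*$ for which the positive infimum of $r_h/(T_j-t)$ over $\{t_1\le t<T_j\}$ tends to zero. Choose $p_j$ at which this ratio is at most twice the infimum, and put $r_j=r_h(p_j)$. Then $r_j\to0$, so $t(p_j)\to t_*$. Lemma \ref{blow} applies with $b=\infty$ and gives the limit $\R^4$. By lower semicontinuity, $r_h(p_j)/r_j\to\infty$, which is absurd. This proves \eqref{rh}.

Suppose that $M_*$ is not $\eta$-flat for some $\eta$. Then there are pairs $(p_j,T_j)$, with $t(p_j)\to t_*$, that admit no chart \eqref{flat}. By \eqref{rh}, Lemma \ref{blow} applies with $r_j=T_j-t(p_j)$ and $b=1$. For large $j$ it provides such a chart, with $r=b'r_j$. This is a contradiction. So Proposition \ref{cont} applies, and $M_*$ lies in a compact subset of $\bM$.

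By the gradient estimate of Gerhardt \cite{Ge} and Bartnik \cite{Ba}, compact CMC Cauchy surfaces that lie in a fixed compact set and have bounded mean curvature are uniformly spacelike. By elliptic regularity, $\Sigma_t$ then converges smoothly, as $t\to t_*$, to a Cauchy surface of mean curvature $t_*$. On this surface $|k|^2\ge t_*^2/3>0$, so $-\Delta+|k|^2$ is invertible and \eqref{lapse} has a positive solution. The implicit function theorem continues the foliation beyond $t_*$. This proves Theorem \ref{main1}. \qed

\end{document}
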